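\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\str#1{\mathbf{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Emb}{Emb}

\begin{document}

\title{Ramsey expansions of all classes with forbidden triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homogeneous structure in a finite binary relational language which is defined by forbidden triangles has a precompact Ramsey expansion. The relations may be asymmetric, the automorphism group may be imprimitive, and amalgamation need not be strong. If there are $\ell$ types of pairs, then every substructure on $k$ vertices has Ramsey degree at most $\ell^{\ell k^3}$. The same bound holds after adding an arbitrary family of Henson constraints.

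Earlier results of this kind treat one family of classes at a time, usually by means of an explicit completion algorithm or a description of the forbidden cycles. Our proof needs neither. It finds a self-similar pair of orbits inside the structure and applies a Hales--Jewett argument to a monoid built from this pair.
\end{abstract}

\maketitle

\section{Introduction}
A countable relational structure is \emph{homogeneous} if each isomorphism between two of its finite substructures is a restriction of an automorphism. Such a structure is determined by its \emph{age}, the class of finite structures which embed into it. In a binary language, the simplest way to specify an age is to list the triangles which may not occur. Homogeneous structures obtained in this way are called \emph{3-constrained}.

They include the rational order, the generic partial order, the generic triangle-free graph, the Urysohn spaces with finitely many distances and the core of Cherlin's catalogue of metrically homogeneous graphs~\cite{Che22}. Many more examples are known~\cite{Che98,Che22,Kon18}. In the terminology of relation algebras, they are the normal representations of finite relation algebras~\cite{Bod18}.

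In this paper we show that all of them have precompact Ramsey expansions (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). We first recall the background and the necessary definitions.

\subsection{Motivation}
Ramsey expansions are used to compute universal minimal flows~\cite{KPT05,NVT13} and to study definability and constraint satisfaction problems~\cite{BPT13}. The central problem of the area, raised by Bodirsky, Pinsker and Tsankov~\cite{BPT13}, is to determine which homogeneous structures have a Ramsey expansion that adds only finitely much information to each finite set. We refer to~\cite{HK25} for a survey.

Some restriction is necessary. Evans, Hubi\v cka and Ne\v set\v ril~\cite{EHN19} gave an $\omega$-categorical structure with no precompact Ramsey expansion. Brenner, Hubi\v cka, Jahel and Ne\v set\v ril~\cite{BHJN26} recently found examples which are homogeneous in a finite language with function symbols.

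On the positive side, the Ne\v set\v ril--R\"odl theorem~\cite{NR77,NR83} covers free amalgamation classes. Beyond it, expansions were found for metric spaces~\cite{Nes07}, homogeneous directed graphs~\cite{JLNW14}, $S$-metric spaces~\cite{HN19,HKNS26}, $\Lambda$-ultrametric spaces~\cite{Bra26} and the metrically homogeneous graphs of Cherlin's catalogue~\cite{ABW26}. The main general tool is the theorem of Hubi\v cka and Ne\v set\v ril~\cite{HN19}. To apply it, one has to identify the definable orders and equivalences and then bound the obstacles to completing a partial structure.

This can be difficult even for 3-constrained classes. For the primitive 3-constrained metrically homogeneous graphs it required the magic completion algorithm of~\cite{ABW26}, and the obstacles were listed afterwards by Hubi\v cka, Kompatscher and Kone\v cn\'y~\cite{HKK}. They report that one of these graphs was at first suspected of having no finite family of obstacles.

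The closest predecessor of our work is Kone\v cn\'y's theory of semigroup-valued metric spaces~\cite{Kon18}, which unifies the symmetric examples above under several hypotheses on a semigroup of distances. He conjectured that it covers all primitive strong amalgamation classes of complete graphs with finitely many edge labels. We do not address this structural conjecture. Instead, we derive finiteness of Ramsey degrees directly from the amalgamation property.

\subsection{The 3-constrained structures}
A language is \emph{binary} if it consists of relations of arity at most two. Let $\str M$ be homogeneous in a finite binary language. The \emph{label} of an ordered pair $(x,y)\in M^2$ is its orbit under $\Aut(\str M)$, and we denote it by $xy$. Pairs with $x=y$ also have labels. There are finitely many labels, and the orbit of any tuple is determined by the labels of its pairs.

\begin{definition}[Triangle constraints]
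A countable homogeneous structure $\str M$ in a finite binary language is \emph{3-constrained} if a finite structure embeds into $\str M$ whenever all its substructures on at most three vertices do.
\end{definition}

The following is the usual way of adding larger constraints to such a class.

\begin{definition}[Henson constraints]
Let $\mathcal T$ be the age of a 3-constrained structure. Let $H$ be a set of labels of pairs of distinct vertices, closed under reversing pairs. We say that $H$ is \emph{avoidable} if any two members of $\mathcal T$ with vertex sets $A\cup\{u\}$ and $A\cup\{v\}$ which agree on $A$ have an amalgam in $\mathcal T$ with $u\neq v$ and $uv\notin H$. A \emph{Henson constraint} for $H$ is a finite structure on at least two vertices in which all pairs of distinct vertices have labels from $H$.
\end{definition}

\begin{definition}[Ramsey degrees]
We write $\str C\longrightarrow(\str B)^{\str A}_{r,t}$ if for every $r$-colouring of the set $\Emb(\str A,\str C)$ of embeddings there is $f\in\Emb(\str B,\str C)$ such that the maps $f\circ e$, $e\in\Emb(\str A,\str B)$, receive at most $t$ colours. The \emph{Ramsey degree} of $\str A$ in a class $\mathcal K$ is the least $t$ such that for all $\str B\in\mathcal K$ and all $r$ there is such a $\str C\in\mathcal K$. The class is \emph{Ramsey} if all its members have degree one.
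\end{definition}

A \emph{precompact Ramsey expansion} of the age $\mathcal K$ of a homogeneous structure $\str M$ is the age $\mathcal K^*$ of a homogeneous relational expansion of $\str M$, such that $\mathcal K^*$ is Ramsey and every member of $\mathcal K$ has only finitely many expansions in $\mathcal K^*$.

\begin{theorem}[Zucker~\cite{Zuc16}]\label{thm:zucker}
Let $\str M$ be a countably infinite homogeneous relational structure with age $\mathcal K$. The following are equivalent:
\begin{enumerate}
\item every member of $\mathcal K$ has finite Ramsey degree;
\item $\mathcal K$ has a precompact Ramsey expansion with the expansion property;
\item the universal minimal flow of $\Aut(\str M)$ is metrisable.
\end{enumerate}
\end{theorem}

\subsection{Our results}

\begin{theorem}\label{thm:main}
Let $\str M$ be a 3-constrained structure with $\ell$ labels. Then every structure on $k$ vertices in the age of $\str M$ has Ramsey degree at most $\ell^{\ell k^3}$.
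\end{theorem}

\begin{theorem}\label{thm:henson}
Let $\mathcal T$ be the age of a 3-constrained structure, let $H$ be avoidable, and let $\mathcal F$ be a finite or infinite family of Henson constraints for $H$. Let $\mathcal K$ consist of those members of $\mathcal T$ which embed no member of $\mathcal F$. Then $\mathcal K$ is an amalgamation class, and the Ramsey degree of each $\str A\in\mathcal K$ is at most its Ramsey degree in $\mathcal T$.
\end{theorem}

Combining these with Theorem~\ref{thm:zucker} we obtain the following. (For finite structures one simply names all vertices.)

\begin{corollary}\label{cor:main}
The age of every 3-constrained structure, with or without additional Henson constraints, has a precompact Ramsey expansion with the expansion property. The automorphism group of the corresponding homogeneous structure has a metrisable universal minimal flow.
\end{corollary}

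The proof does not produce the expansion explicitly, and it does not cover arbitrary constraints on four or more vertices. We return to both points in Section~\ref{sec:larger}.

Several ingredients have well-known ancestors. Tracking the moments at which the age of an orbit decreases goes back to Sauer~\cite{Sau03} and is central to the work of Dobrinen~\cite{Dob20} and Zucker~\cite{Zuc22} on big Ramsey degrees. Applying variable words to types is an idea of Hubi\v cka~\cite{Hub25}, developed further in~\cite{BCD23}. Lemma~\ref{lem:hj} is a form of the idempotent proof of the Hales--Jewett theorem~\cite{FK89,BBH94}. Theorem~\ref{thm:henson} is derived from the Ne\v set\v ril--R\"odl theorem in the spirit of the partite construction. The new steps are the minimal pair of Section~\ref{sec:pair} and the monoid of Section~\ref{sec:histories}.

\section{Networks and orbits}
In this section $\str M$ is a 3-constrained structure, $G=\Aut(\str M)$, and $G_E$ is the pointwise stabiliser of a finite set $E\subseteq M$. Since amalgamation need not be strong, we allow distinct vertices of our finite objects to denote the same vertex of $\str M$.

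\begin{definition}[Networks]
Let $V$ be a finite set with a label $uv$ assigned to each $(u,v)\in V^2$. A \emph{realisation} of $V$ is a label-preserving map $V\to M$, not necessarily injective. We call $V$ a \emph{network} if each of its subsets with at most three elements has a realisation.
\end{definition}

\begin{lemma}\label{lem:network}
Every network has a realisation, and any two of its realisations differ by an element of $G$.
\end{lemma}
\begin{proof}
Put $u\sim v$ if $uv$ is the label of a pair of equal vertices. By looking at triples, we see that $\sim$ is an equivalence and that labels depend only on its classes. All substructures of the quotient on at most three vertices embed into $\str M$, and hence so does the quotient. The second claim is homogeneity.
\end{proof}

An \emph{$E$-orbit} is an orbit of $G_E$ on $M$. There are finitely many $E$-orbits, and the $E$-orbit of $x$ is determined by $xx$ and the labels $ex$ for $e\in E$. For $E$-orbits $X$ and $Y$ put
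$$\Lambda(X,Y)=\{xy : x\in X,\ y\in Y\}.$$
A network is \emph{sorted} over $E$ if each vertex $v$ is assigned an $E$-orbit $X_v$, its \emph{sort}, so that $uv\in\Lambda(X_u,X_v)$ for all $u$ and $v$. A realisation is \emph{sorted} if it maps each $v$ into $X_v$.

\begin{lemma}\label{lem:sorted}
Every sorted network has a sorted realisation, which can be chosen to extend any given sorted realisation of a subnetwork. Two sorted networks which agree on their intersection extend to a sorted network on their union.
\end{lemma}
\begin{proof}
Add a disjoint copy of $E$ to the network, and for $e\in E$ put $ev=ex$, where $x\in X_v$. A triple $e,u,v$ has a realisation because $uv\in\Lambda(X_u,X_v)$, and triples with two vertices in $E$ clearly have one. So we have a network. By Lemma~\ref{lem:network} it has a realisation which is the identity on $E$, and this realisation is sorted. By the same lemma, two sorted realisations of a subnetwork differ by an element of $G_E$, which gives the extension property.

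For the last claim, realise the first network, extend the realisation of the intersection to the second one, and read off the missing labels in $\str M$.
\end{proof}

\begin{definition}[Degree of an orbit]
The \emph{degree} $t(X)$ of an $E$-orbit $X$ is the least $t$ such that for every colouring $\chi$ of $X$ by finitely many colours and every finite $B\subseteq X$ there is a label-preserving map $f\colon B\to X$ with $|\chi(f(B))|\leq t$.
\end{definition}

Note that every such $f$ is a restriction of an element of $G_E$.

Let $\chi$ and $\chi'$ be colourings of an $E$-orbit $X$, and let $F\supseteq E$ be finite. We write $\chi'\preceq_F\chi$ if for every finite $B\subseteq X$ there is $g\in G_F$ such that $\chi'$ and $\chi\circ g$ agree on $B$. This relation is transitive, and it remains true when $F$ is made smaller. It implies that $\chi'(O)\subseteq\chi(O)$ for every $F$-orbit $O\subseteq X$.

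\begin{lemma}\label{lem:limit}
For every finite colouring $\chi$ of $X$ and every finite $F\supseteq E$ there is $\chi'\preceq_F\chi$ such that $|\chi'(O)|\leq t(O)$ for every $F$-orbit $O\subseteq X$.
\end{lemma}
\begin{proof}
By the preceding remarks we may treat the orbits one after another. Write $O$ as an increasing union of finite sets $B_n$, and choose $g_n\in G_F$ with $|\chi(g_n(B_n))|\leq t(O)$. Any cluster point of the sequence $\chi\circ g_n$ in the product topology takes at most $t(O)$ values on $O$.
\end{proof}

\section{Proof strategy}
We shall bound $t(X)$ by induction, passing to suborbits in which fewer labels occur.

\begin{definition}[Blunt and sharp labels]
Let $X$ and $Y$ be $E$-orbits. A label $\alpha\in\Lambda(Y,X)$ is \emph{blunt} (for $X$) if for every $r\in\Lambda(X,X)$ there are $u,x,x'\in M$ with $ux=ux'=\alpha$ and $xx'=r$. Otherwise $\alpha$ is \emph{sharp}.
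\end{definition}

For instance, in the Urysohn space with distances $0,1,\ldots,\delta$, the distance $\alpha$ is sharp for the whole space precisely when $2\alpha<\delta$. Whether a label is sharp depends on $X$ only through $\Lambda(X,X)$. Lemma~\ref{lem:sorted}, applied to the triple $u,x,x'$, gives the following.

\begin{observation}\label{obs:blunt}
Let $u\in Y$, $\alpha\in\Lambda(Y,X)$ and $X'=\{x\in X: ux=\alpha\}$. Then $X'$ is an $(E\cup\{u\})$-orbit, and $\Lambda(X',X')=\Lambda(X,X)$ if and only if $\alpha$ is blunt.
\end{observation}

The inductive step is the next proposition. By a \emph{suborbit} of an $E$-orbit $X$ we mean an $F$-orbit contained in $X$, for some finite $F\supseteq E$.

\begin{proposition}\label{prop:step}
Let $X$ and $Y$ be $E$-orbits in a 3-constrained structure, and assume that $\Lambda(Y,X)$ contains a sharp label. Suppose that $t(O)\leq t$ for every suborbit $O$ of $X$ with $\Lambda(O,O)\neq\Lambda(X,X)$. Then $t(X)\leq|\Lambda(Y,X)|\cdot t$.
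\end{proposition}

The proposition concerns colourings of vertices only. This is enough because it applies to structures with arbitrary definable equivalences and algebraic closure, so tuples can be regarded as vertices. Let $\str M^{[k]}$ be the structure whose vertex set is the disjoint union of $M$ and $M^k$, with one binary relation for each orbit of $G$ on ordered pairs of these vertices.

\begin{lemma}\label{lem:tuples}
If $\str M$ is 3-constrained, then so is $\str M^{[k]}$. Every isomorphism between finite substructures of $\str M^{[k]}$ is induced by an element of $G$.
\end{lemma}
\begin{proof}
We view elements of $M$ as tuples of length one. The label of a pair of tuples carries the same information as the lengths of the tuples and all labels between their coordinates. So a finite partial isomorphism of $\str M^{[k]}$ induces one of $\str M$, and the latter extends to an element of $G$.

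Let $\str V$ be a finite structure all of whose substructures on at most three vertices embed into $\str M^{[k]}$. Replace each vertex by the appropriate number of formal coordinates and label their pairs as $\str V$ prescribes. Any three coordinates come from at most three vertices, so this is a network for $\str M$. A realisation of it gives an embedding of $\str V$ into $\str M^{[k]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:step}]
By Lemma~\ref{lem:tuples}, the orbits of $\str M^{[k]}$ over finite sets are the orbits of the groups $G_E$, where $E\subseteq M$ is finite. Let $X\subseteq M^k$ be such an orbit. Its projections $X_1,\ldots,X_k$ are $E$-orbits in $\str M$, and we put
$$\rho(X)=\sum_{i,j=1}^k|\Lambda(X_i,X_j)|\leq\ell k^2.$$

Let $O$ be a suborbit of $X$. Then $\Lambda(O_i,O_j)\subseteq\Lambda(X_i,X_j)$ for all $i,j$. If $\rho(O)=\rho(X)$, then these inclusions are equalities. In that case Lemma~\ref{lem:sorted} realises the $2k$ coordinates of any two members of $X$ in the sorts $O_1,\ldots,O_k$, and the resulting tuples lie in $O$. Hence $\Lambda(O,O)\neq\Lambda(X,X)$ implies $\rho(O)<\rho(X)$.

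We show that $t(X)\leq\ell^{k\rho(X)}$ by induction on $\rho(X)$. This is clear if $|X|=1$. Otherwise some projection $Y=X_i$ has at least two elements. For $x\in X$, the label of the pair $(x_i,x)$ is sharp, since two tuples with this label to the same vertex have the same $i$-th coordinate. As $|\Lambda(Y,X)|\leq\ell^k$, Proposition~\ref{prop:step} for $\str M^{[k]}$ gives
$$t(X)\leq\ell^k\cdot\ell^{k(\rho(X)-1)}=\ell^{k\rho(X)}.$$

Now let $\str A$ have $k$ vertices and take $E=\emptyset$ and $X=\Emb(\str A,\str M)\subseteq M^k$. For a finite $\str B\subseteq\str M$, every label-preserving map $\Emb(\str A,\str B)\to X$ is induced by an element of $G$. Thus $\str M\longrightarrow(\str B)^{\str A}_{r,t(X)}$ for all $r$. By compactness, $\str M$ can be replaced by a finite substructure.
\end{proof}

It remains to prove Proposition~\ref{prop:step}. Given a finite $B\subseteq X$, we add a sequence of auxiliary vertices such that each $b\in B$ has a sharp label to one of them. The first such vertex puts $b$ in a suborbit with fewer labels, where $t$ colours suffice. The difficulty is that this set of $t$ colours depends on the labels between $b$ and all earlier auxiliary vertices, which we call the history of $b$.

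In Section~\ref{sec:pair} we choose the orbit from which the auxiliary vertices are taken. This choice makes it possible to multiply histories (Section~\ref{sec:histories}). A Hales--Jewett argument (Section~\ref{sec:hj}) then removes the dependence on the history (Section~\ref{sec:proof}).

\section{Minimal pairs of orbits}\label{sec:pair}
Let $X$, $Y$, $E$ and $t$ be as in Proposition~\ref{prop:step}, and put $C=\Lambda(X,X)$. Consider all pairs $(X',Z')$ of orbits over a common finite superset of $E$ such that
\begin{enumerate}
\item $X'\subseteq X$ and $Z'\subseteq Y$;
\item $\Lambda(X',X')=C$; and
\item $\Lambda(Z',X')$ contains a sharp label.
\end{enumerate}
One such pair is $(X,Y)$. Choose one for which $|\Lambda(Z',X')|+|\Lambda(Z',Z')|$ is the least possible.

By Lemma~\ref{lem:sorted}, every finite subset of $X$ has a label-preserving map into $X'$, so $t(X)\leq t(X')$. The hypothesis on suborbits passes to $X'$. We may therefore rename the chosen pair to $(X,Z)$ and its finite set of parameters to $E$. We keep this notation until the end of Section~\ref{sec:proof} and put
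$$P=\Lambda(Z,X),\qquad Q=\Lambda(Z,Z).$$
Our goal is to prove that $t(X)\leq|P|\cdot t$.

From now on, all networks are sorted over $E$ with sorts $Z$ and $X$, and all their realisations are sorted. When we specify a network, it is understood that reversed pairs get reversed labels and that $vv$ is the equality label of the sort of $v$. Provided that the labels are taken from $Q$, $P$ and $C$ as the sorts require, only triples of distinct vertices need to be checked.

\begin{definition}[Free and dead pairs]\label{defn:free}
Let $\alpha\in P$ be blunt and let $s\in Q$. The pair $(\alpha,s)$ is \emph{free} if the following hold:
\begin{enumerate}
\item[(F1)] for every $\gamma\in P$ there are $d,z,x\in M$ with $dx=\alpha$, $dz=s$ and $zx=\gamma$;
\item[(F2)] for every $s'\in Q$ there are $d,z,z'\in M$ with $dz=dz'=s$ and $zz'=s'$.
\end{enumerate}
It is \emph{dead} if there are no $d,z,x\in M$ such that $dx=\alpha$, $dz=s$ and $zx$ is a sharp label from $P$.
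\end{definition}

\begin{lemma}\label{lem:dichotomy}
If $\alpha\in P$ is blunt and $s\in Q$, then $(\alpha,s)$ is free or dead.
\end{lemma}
\begin{proof}
Suppose that it is not dead. By Lemma~\ref{lem:sorted}, the triple which witnesses this can be found with $d,z\in Z$ and $x\in X$. Consider the $(E\cup\{d\})$-orbits
$$X'=\{x'\in X: dx'=\alpha\},\qquad Z'=\{z'\in Z: dz'=s\}.$$
We have $\Lambda(X',X')=C$ by Observation~\ref{obs:blunt}, and $\Lambda(Z',X')$ contains the sharp label $zx$. Moreover, $\Lambda(Z',X')\subseteq P$ and $\Lambda(Z',Z')\subseteq Q$. By the minimality of $(X,Z)$ both inclusions are equalities. The first equality gives (F1) and the second gives (F2).
\end{proof}

\section{The monoid of histories}\label{sec:histories}
A \emph{base} is a network $D$ on $\{1,\ldots,n\}$, $n\geq0$, all of whose vertices have sort $Z$. We write $D|m$ for its restriction to $\{1,\ldots,m\}$, and we use the same notation for initial segments of words.

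\begin{definition}[Histories]
A \emph{history} is a triple $(D,q,w)$, where $D$ is a base with $n$ vertices, $q\in Q^n$ and $w\in P^n$, such that
\begin{enumerate}
\item each $w_i$ is blunt and each pair $(w_i,q_i)$ is free;
\item adding to $D$ a vertex $z$ of sort $Z$ with $iz=q_i$ for all $i$ gives a network; and
\item adding to $D$ a vertex $x$ of sort $X$ with $ix=w_i$ for all $i$ gives a network.
\end{enumerate}
We denote the network in (2) by $D+q$ and regard it as a base with last vertex $z=n+1$.
\end{definition}

The \emph{product} of two histories is
$$(D,q,w)\cdot(D',q',w')=(D'',qq',ww').$$
Here $qq'$ and $ww'$ are concatenations, and $D''$ consists of $D$ followed by $D'$, with
\begin{equation}\label{eq:nest}
ij=q_i\qquad\text{for all } i\in D \text{ and } j\in D'.
\end{equation}
In other words, the second base is placed in the orbit of $z$ over the first one.

\begin{lemma}\label{lem:monoid}
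The histories form a monoid $S$. The first two components of a product depend only on the first two components of the factors.
\end{lemma}
\begin{proof}
To see that the product is a history, we check the triples which meet both $D$ and $D'$. Let $i,i'\in D$ and $j,j'\in D'$. The triple $i,i',j$ has the same labels as $i,i',z$ in $D+q$. The triples $i,j,j'$ and $i,j,z$ have realisations by (F2) for $(w_i,q_i)$. The triple $i,j,x$ has one by (F1) for the same pair.

In a product of three histories, with either bracketing, the label from a vertex $i$ to any vertex of a later factor is the entry of $q$ belonging to $i$. So the product is associative. The empty history is the identity, and the last claim is clear.
\end{proof}

Next, we turn a colouring of $X$ into a colouring of $S$. Fix a finite colouring $\chi$ of $X$. By recursion on $n$ we choose, for each base $D$ with $n$ vertices, a realisation $e_D$ and a colouring $\chi_D$ of $X$. Let $F_D$ be the union of $E$ and the image of $e_D$. For the empty base we put $\chi_D=\chi$. For $n\geq1$, Lemmas~\ref{lem:sorted} and~\ref{lem:limit} allow us to arrange that
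\begin{itemize}
\item $e_D$ extends $e_{D|(n-1)}$;
\item $\chi_D\preceq_{F_D}\chi_{D|(n-1)}$; and
\item $\chi_D$ takes at most $t$ values on each $F_D$-orbit $O\subseteq X$ with $\Lambda(O,O)\neq C$.
\end{itemize}
For $w\in P^n$ put
$$X(D,w)=\{x\in X: e_D(i)\,x=w_i\text{ for all }i\},\qquad T(D,w)=\chi_D(X(D,w)).$$
The set $X(D,w)$ is empty or an $F_D$-orbit. If $w_n$ is sharp, then not all labels from $C$ occur in it, and so $|T(D,w)|\leq t$.

\begin{definition}[Colour of a history]
The \emph{colour} $\kappa(h)$ of a history $h=(D,q,w)$ is the function which assigns to each sharp $\beta\in P$ the set $T(D+q,w\beta)$.
\end{definition}

The map $\kappa$ takes finitely many values.

\section{Variable words}\label{sec:hj}
In this section $S$ may be any monoid. A \emph{variable word} $\omega$ is a finite sequence of elements of $S\cup\{*\}$. For $a\in S$, we denote by $\omega(a)$ the product of this sequence with each $*$ replaced by $a$.

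\begin{lemma}\label{lem:hj}
For every finite colouring $\kappa$ of $S$ there is a colouring $\kappa^*$ of $S$ with the following properties:
\begin{enumerate}
\item\label{hj:1} For every finite $S_0\subseteq S$ there is $c\in S$ such that $\kappa(ch)=\kappa^*(h)$ for all $h\in S_0$.
\item\label{hj:2} For all $a_1,\ldots,a_m\in S$ there is a variable word $\omega$ such that $\kappa^*(a_j\,\omega(a_j))=\kappa^*(1)$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta S$ be the compact space of ultrafilters on $S$, with the multiplication
$$pp'=\lim_{b\to p'}\lim_{a\to p}ab.$$
We use the following standard facts~\cite[Chapters~2 and~4]{HS12}, stated here with left and right interchanged. The multiplication is associative. The map $p'\mapsto pp'$ is continuous for every $p\in\beta S$, and the map $p\mapsto pb$ is continuous for every $b\in S$. Every non-empty closed subsemigroup of $(\beta S)^m$ contains an idempotent. Finally, $\beta S$ has a \emph{minimal} idempotent, that is, an idempotent $p$ such that every idempotent $f$ with $pf=fp=f$ equals $p$.

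Fix such a $p$, extend $\kappa$ continuously to $\beta S$, and put
$$\kappa^*(h)=\kappa(ph)=\lim_{c\to p}\kappa(ch).$$
Then (\ref{hj:1}) holds, because $p$ is closed under finite intersections.

For (\ref{hj:2}), let $R\subseteq S^m$ consist of all tuples $(\omega(a_1),\ldots,\omega(a_m))$. This is a subsemigroup which contains the diagonal and $\bar a=(a_1,\ldots,a_m)$. By the two continuity properties, its closure $\overline R$ in $(\beta S)^m$ is also a subsemigroup, and it contains $\bar p=(p,\ldots,p)$.

The set $\bar p\bar a\overline R$ is a closed right ideal of $\overline R$, so it contains an idempotent $e$. We have $\bar pe=e$. Hence $f=e\bar p$ is an idempotent with $\bar pf=f\bar p=f$, and the minimality of $p$, applied in each coordinate, gives $f=\bar p$. Consequently $\bar p\in\bar p\bar a\overline R$. This shows that the open set
$$\{y\in(\beta S)^m:\kappa(pa_jy_j)=\kappa(p)\text{ for all }j\}$$
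meets $\overline R$. It therefore meets $R$, which is (\ref{hj:2}).
\end{proof}

\section{Proof of Proposition~\ref{prop:step}}\label{sec:proof}
Let $\kappa^*$ be obtained by Lemma~\ref{lem:hj} from the colouring $\kappa$ of the monoid of histories. Fix a finite $B\subseteq X$ and regard it as a network with all vertices of sort $X$.

A \emph{configuration} is a network on a disjoint union $D\cup B$ which extends both $B$ and a base $D$. For $b\in B$ we denote by $w^b$ the word $(ib)_{i\in D}$. We say that $b$ is \emph{settled} if $w^b$ contains a sharp label. In that case let $m=m(b)$ be the position of the first sharp label, let $\beta(b)$ be this label, and put
$$h(b)=\bigl(D|(m-1),\ (im)_{i<m},\ (ib)_{i<m}\bigr),$$
where $im$ and $ib$ are labels in the configuration. This is a history. Indeed, for $i<m$ the label $ib$ is blunt, and the triple $i,m,b$ shows that $(ib,im)$ is not dead. So this pair is free by Lemma~\ref{lem:dichotomy}.

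A configuration is \emph{good} if $\kappa^*(h(b))=\kappa^*(1)$ for every settled $b$.

\begin{lemma}\label{lem:settle}
There is a good configuration in which every vertex of $B$ is settled.
\end{lemma}
\begin{proof}
The configuration with the empty base is good. Let $N$ be a good configuration with base $D$ and with an unsettled vertex $b_0$. We shall extend $N$ to a good configuration with more settled vertices.

\smallskip\noindent\emph{Adding a sharp label.}
By Lemma~\ref{lem:sorted} we can extend $N$ to a network $N_z$ with one new vertex $z$ of sort $Z$ such that $zb_0$ is sharp. Put $q_i=iz$ for $i\in D$. Let $U$ be the set of those $b\in B$ which are unsettled in $N$ and for which all pairs $(ib,q_i)$, $i\in D$, are free. Then $b_0\in U$ by Lemma~\ref{lem:dichotomy}.

For each $b\in U$, the triple $a_b=(D,q,w^b)$ is a history. By Lemma~\ref{lem:hj}(\ref{hj:2}) there is a variable word $\omega$ such that
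$$\kappa^*(a_b\,\omega(a_b))=\kappa^*(1)\qquad\text{for all }b\in U.$$
By Lemma~\ref{lem:monoid} we can write $a_b\,\omega(a_b)=(D',q',v^b)$, where $D'$ and $q'$ do not depend on $b$. The base $D$ is an initial segment of $D'$.

\smallskip\noindent\emph{Inserting the variable word.}
Label the pairs of $D'\cup\{z\}\cup U$ as follows. Keep the labels of $D'$, keep the labels of $N_z$ on $\{z\}\cup U$, and put $jz=q'_j$ and $jb=v^b_j$ for $j\in D'$ and $b\in U$. We claim that this is a network $N'$. There are four kinds of triples.
\begin{enumerate}
\item Triples inside $\{z\}\cup U$ occur in $N_z$.
\item Triples with at least two vertices in $D'$ have realisations because each $(D',q',v^b)$ is a history.
\item A triple $j,z,b$ has a realisation by (F1), because $(v^b_j,q'_j)$ is free and $zb\in P$.
\item Consider a triple $j,b,b'$. If $j$ comes from a constant factor of $\omega$, then $jb=jb'$ is blunt and $bb'\in C$, so the triple has a realisation. Otherwise $j$ comes from the initial factor or from an occurrence of $*$, and so it is a copy of some $i\in D$. Then the triple has the same labels as $i,b,b'$ in $N$.
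\end{enumerate}

The networks $N'$ and $N_z$ agree on their intersection $D\cup\{z\}\cup U$. By Lemma~\ref{lem:sorted} they extend to a network on $D'\cup\{z\}\cup B$. We regard it as a configuration with base $D'+q'$, whose last vertex is $z$.

\smallskip\noindent\emph{The new configuration is good.}
If $b$ was settled in $N$, then $h(b)$ has not changed.

If $b\in U$, then all labels in $v^b$ are blunt. So $b$ is now settled precisely when $zb$ is sharp, and in that case $h(b)=a_b\,\omega(a_b)$, as required. This applies in particular to $b_0$.

Finally, let $b\notin U$ be unsettled in $N$. By Lemma~\ref{lem:dichotomy} there is $i\in D$ such that $(ib,q_i)$ is dead. Every new vertex $j$ of the base satisfies $ij=q_i$, by~(\ref{eq:nest}) if $j\in D'\setminus D$ and by definition if $j=z$. Hence $jb$ is not sharp, and $b$ remains unsettled.
\end{proof}

\begin{lemma}\label{lem:prefix}
There is a configuration in which every $b\in B$ is settled and satisfies $\kappa(h(b))=\kappa^*(1)$.
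\end{lemma}
\begin{proof}
Take the configuration from Lemma~\ref{lem:settle} and let $D$ be its base. By Lemma~\ref{lem:hj}(\ref{hj:1}) there is a history $c=(D^0,q^0,w^0)$ such that $\kappa(c\,h(b))=\kappa^*(h(b))=\kappa^*(1)$ for all $b\in B$. Put $D^0$ in front of $D$ and set
$$ij=q^0_i,\qquad ib=w^0_i\qquad\text{for } i\in D^0,\ j\in D,\ b\in B.$$
Triples with at least two vertices in $D^0$ have realisations because $c$ is a history. Triples $i,j,j'$ and $i,j,b$ have realisations by (F2) and (F1), respectively. Triples $i,b,b'$ have realisations because $w^0_i$ is blunt. So we obtain a configuration, and the history of each $b$ in it is $c\,h(b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Take the configuration from Lemma~\ref{lem:prefix} and let $D$ be its base. By Lemma~\ref{lem:sorted} it has a realisation $f$ which extends $e_D$. Let $b\in B$ and $m=m(b)$. Then $f(b)$ lies in the $F_{D|m}$-orbit $X(D|m,w^b|m)$. Since $\chi_D\preceq_{F_{D|m}}\chi_{D|m}$, we get
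$$\chi_D(f(b))\in T(D|m,w^b|m)=\kappa(h(b))\bigl(\beta(b)\bigr)=\kappa^*(1)\bigl(\beta(b)\bigr).$$
The last set has at most $t$ elements and depends only on $\beta(b)\in P$. Thus $\chi_D$ takes at most $|P|\cdot t$ values on $f(B)$.

As $\chi_D\preceq_E\chi$, there is $g\in G_E$ such that $\chi$ takes the same values on $g(f(B))$. The map $g\circ f$ from $B$ to $X$ preserves labels, and so $t(X)\leq|P|\cdot t$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Henson constraints}
We use the Ne\v set\v ril--R\"odl theorem~\cite{NR77,NR83} in the following form: if a class of finite relational structures is closed under substructures and free amalgams, then the class of all its linearly ordered members is Ramsey.

\begin{proof}[Proof of Theorem~\ref{thm:henson}]
By choosing the missing labels one at a time, we see that every amalgamation problem in $\mathcal T$ has a strong solution in which no new label belongs to $H$. A Henson constraint in such an amalgam lies in one of the two sides. So $\mathcal K$ is an amalgamation class.

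Let $\str A,\str B\in\mathcal K$, let $t$ be the Ramsey degree of $\str A$ in $\mathcal T$, and choose $\str C_0\in\mathcal T$ with $\str C_0\longrightarrow(\str B)^{\str A}_{r,t}$. Fix a linear order of $C_0$. Let $\mathcal P$ be the class of finite graphs $\Gamma$ equipped with a map $\pi$ from the vertices to $C_0$ such that, on every clique, $\pi$ is injective and its image induces a member of $\mathcal K$. We encode $\pi$ by unary relations. Then $\mathcal P$ is closed under substructures and free amalgams.

For $e\in\Emb(\str A,\str C_0)$, let $\Gamma_e\in\mathcal P$ be the clique on $e(A)$, with $\pi$ the inclusion and with the order inherited from $C_0$. Define $\Gamma_f$ in the same way for $f\in\Emb(\str B,\str C_0)$. Let $\Gamma_0$ be the disjoint union of all the $\Gamma_f$, with any linear order extending their orders. We apply the Ne\v set\v ril--R\"odl theorem once for each $e$. This gives an ordered $\Gamma\in\mathcal P$ such that every $r$-colouring of the copies of the graphs $\Gamma_e$ in $\Gamma$ admits a copy of $\Gamma_0$ in which the colour depends only on $e$.

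Next, we define a structure $\str C$ on the vertices of $\Gamma$. Strong amalgamation lets us duplicate any vertex of a member of $\mathcal T$ over all the other vertices. Starting from a substructure of $\str C_0$, we thus obtain a member of $\mathcal T$ on the vertices of $\Gamma$ in which $uv=\pi(u)\pi(v)$ whenever $\pi(u)\neq\pi(v)$. Now go through the pairs of distinct non-adjacent vertices $u,v$ of $\Gamma$. For each of them, erase the label $uv$ and amalgamate over the remaining vertices so that $uv\notin H$.

The result is a structure $\str C\in\mathcal T$. Every copy of a Henson constraint in $\str C$ is a clique of $\Gamma$, and $\pi$ is an embedding on such cliques. By the definition of $\mathcal P$ it follows that $\str C\in\mathcal K$.

Finally, take an $r$-colouring of $\Emb(\str A,\str C)$. Each copy of $\Gamma_e$ in $\Gamma$ determines an embedding $\str A\to\str C$ which lifts $e$, and so it receives a colour. Choose a copy of $\Gamma_0$ in which this colour depends only on $e$. This defines a colouring of $\Emb(\str A,\str C_0)$, where we colour $e$ arbitrarily if $\Gamma_e$ does not occur in $\Gamma_0$. There is $f\in\Emb(\str B,\str C_0)$ on which at most $t$ colours appear. The clique $\Gamma_f$ in our copy of $\Gamma_0$ then gives an embedding of $\str B$ into $\str C$ with at most $t$ colours. Hence $\str C\longrightarrow(\str B)^{\str A}_{r,t}$.
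\end{proof}

\section{Larger constraints}\label{sec:larger}
We finish with the limits of the method. If a homogeneous structure in a finite binary language is defined by finitely many forbidden substructures of any size, then its orbits over finite sets still have only finitely many different ages. So a minimal pair can be chosen as in Section~\ref{sec:pair}.

The obstacle lies in Lemma~\ref{lem:settle}. A forbidden structure on four vertices could use two vertices of $U$ with different histories together with two base vertices from different factors of the variable word. Theorem~\ref{thm:henson} avoids this problem for Henson constraints, but we have not been able to overcome it in general.

\begin{question}
Does the age of every homogeneous structure in a finite binary language have a precompact Ramsey expansion?
\end{question}

Bodirsky, Pinsker and Tsankov~\cite{BPT13} asked for more than precompactness, namely for a Ramsey expansion in a finite relational language. The bound in Theorem~\ref{thm:main} is exponential in a polynomial of $k$, as it would be for such an expansion. However, our minimal pairs are chosen separately for each orbit of tuples, and the proof does not bound the arity of the relations needed.

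\begin{question}
Does every 3-constrained structure have a homogeneous Ramsey expansion in a finite relational language?
\end{question}

\begin{thebibliography}{BHJN26}

\bibitem[ABH+26]{ABW26}
A.~Aranda, D.~Bradley-Williams, J.~Hubi\v cka, M.~Karamanlis, M.~Kompatscher, M.~Kone\v cn\'y, and M.~Pawliuk.
Ramsey expansions of metrically homogeneous graphs.
\emph{European J. Combin.}, 132:104255, 2026.

\bibitem[BBH94]{BBH94}
V.~Bergelson, A.~Blass, and N.~Hindman.
Partition theorems for spaces of variable words.
\emph{Proc. London Math. Soc.}, 68:449--476, 1994.

\bibitem[BCD+23]{BCD23}
M.~Balko, D.~Chodounsk\'y, N.~Dobrinen, J.~Hubi\v cka, M.~Kone\v cn\'y, J.~Ne\v set\v ril, and A.~Zucker.
Ramsey theorem for trees with successor operation.
Preprint, 2023.

\bibitem[BHJN26]{BHJN26}
S.~Brenner, J.~Hubi\v cka, C.~Jahel, and J.~Ne\v set\v ril.
Parity obstructions to precompact Ramsey expansions.
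arXiv:2611.38698, 2026.

\bibitem[Bod18]{Bod18}
M.~Bodirsky.
Finite relation algebras with normal representations.
arXiv:1810.13335, 2018.

\bibitem[BPT13]{BPT13}
M.~Bodirsky, M.~Pinsker, and T.~Tsankov.
Decidability of definability.
\emph{J. Symbolic Logic}, 78:1036--1054, 2013.

\bibitem[Bra26]{Bra26}
S.~Braunfeld.
Ramsey expansions of $\Lambda$-ultrametric spaces.
\emph{European J. Combin.}, 132:104257, 2026.

\bibitem[Che98]{Che98}
G.~Cherlin.
The classification of countable homogeneous directed graphs and countable homogeneous $n$-tournaments.
\emph{Mem. Amer. Math. Soc.}, 131(621), 1998.

\bibitem[Che22]{Che22}
G.~Cherlin.
\emph{Homogeneous Ordered Graphs, Metrically Homogeneous Graphs, and Beyond}, Volumes I and II.
Cambridge University Press, 2022.

\bibitem[Dob20]{Dob20}
N.~Dobrinen.
The Ramsey theory of the universal homogeneous triangle-free graph.
\emph{J. Math. Log.}, 20:2050012, 2020.

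\bibitem[EHN19]{EHN19}
D.~M. Evans, J.~Hubi\v cka, and J.~Ne\v set\v ril.
Automorphism groups and Ramsey properties of sparse graphs.
\emph{Proc. London Math. Soc.}, 119:515--546, 2019.

\bibitem[FK89]{FK89}
H.~Furstenberg and Y.~Katznelson.
Idempotents in compact semigroups and Ramsey theory.
\emph{Israel J. Math.}, 68:257--270, 1989.

\bibitem[HK25]{HK25}
J.~Hubi\v cka and M.~Kone\v cn\'y.
Twenty years of Ne\v set\v ril's classification programme of Ramsey classes.
arXiv:2501.17293, 2025.

\bibitem[HKK18]{HKK}
J.~Hubi\v cka, M.~Kompatscher, and M.~Kone\v cn\'y.
Forbidden cycles in metrically homogeneous graphs.
arXiv:1808.05177, 2018.

\bibitem[HKNS26]{HKNS26}
J.~Hubi\v cka, M.~Kone\v cn\'y, J.~Ne\v set\v ril, and N.~Sauer.
Ramsey expansions of $S$-metric spaces.
arXiv:2610.26167, 2026.

\bibitem[HN19]{HN19}
J.~Hubi\v cka and J.~Ne\v set\v ril.
All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms).
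\emph{Adv. Math.}, 356:106791, 2019.

\bibitem[HS12]{HS12}
N.~Hindman and D.~Strauss.
\emph{Algebra in the Stone--\v Cech Compactification}.
De Gruyter, second edition, 2012.

\bibitem[Hub25]{Hub25}
J.~Hubi\v cka.
Big Ramsey degrees using parameter spaces.
\emph{Adv. Math.}, 478, 2025.

\bibitem[JLNW14]{JLNW14}
J.~Jasi\'nski, C.~Laflamme, L.~Nguyen Van Th\'e, and R.~Woodrow.
Ramsey precompact expansions of homogeneous directed graphs.
\emph{Electron. J. Combin.}, 21(4), 2014.

\bibitem[Kon18]{Kon18}
M.~Kone\v cn\'y.
Semigroup-valued metric spaces.
arXiv:1810.08963, 2018.

\bibitem[KPT05]{KPT05}
A.~S. Kechris, V.~G. Pestov, and S.~Todor\v cevi\'c.
Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups.
\emph{Geom. Funct. Anal.}, 15:106--189, 2005.

\bibitem[Ne\v s07]{Nes07}
J.~Ne\v set\v ril.
Metric spaces are Ramsey.
\emph{European J. Combin.}, 28:457--468, 2007.

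\bibitem[NR77]{NR77}
J.~Ne\v set\v ril and V.~R\"odl.
Partitions of finite relational and set systems.
\emph{J. Combin. Theory Ser. A}, 22:289--312, 1977.

\bibitem[NR83]{NR83}
J.~Ne\v set\v ril and V.~R\"odl.
Ramsey classes of set systems.
\emph{J. Combin. Theory Ser. A}, 34:183--201, 1983.

\bibitem[NVT13]{NVT13}
L.~Nguyen Van Th\'e.
More on the Kechris--Pestov--Todorcevic correspondence: precompact expansions.
\emph{Fund. Math.}, 222:19--47, 2013.

\bibitem[Sau03]{Sau03}
N.~Sauer.
Canonical vertex partitions.
\emph{Combin. Probab. Comput.}, 12:671--704, 2003.

\bibitem[Zuc16]{Zuc16}
A.~Zucker.
Topological dynamics of automorphism groups, ultrafilter combinatorics, and the generic point problem.
\emph{Trans. Amer. Math. Soc.}, 368:6715--6740, 2016.

\bibitem[Zuc22]{Zuc22}
A.~Zucker.
On big Ramsey degrees for binary free amalgamation classes.
\emph{Adv. Math.}, 408:108585, 2022.

\end{thebibliography}

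\end{document}
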